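\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\uad}{\mathcal{U}_{\mathrm{ad}}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Polynomial Strichartz bounds for the critical wave equation]{Polynomial Strichartz bounds and optimal control for the energy-critical wave equation on bounded domains in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

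\begin{abstract}
We consider the defocusing quintic wave equation with a source term and Dirichlet conditions on an arbitrary smooth bounded domain in $\R^3$. We prove that the $L^4_tL^{12}_x$ norm of the solution is bounded by a polynomial in the natural norms of the initial data and the source. The degree of the polynomial does not depend on the domain. On such domains the norm was known to be finite, but no bound in terms of the data was available. By scaling we also obtain a polynomial bound on $\R^3$, which improves an exponential bound of Tao and confirms his conjecture. As an application, the optimal control problem of Kunisch and Meinlschmidt has a solution even if the Strichartz norm is omitted from the objective.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and let $\sT>0$. We study the optimal control problem
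\begin{equation}\label{OCP}\tag{OCP}
\min_{y,u}\ \ell(y,u)\quad\text{subject to}\quad u\in\uad,\quad y\text{ solves \eqref{CWE}},
\end{equation}
and, above all, its state equation
\begin{equation}\label{CWE}\tag{CWE}
\left.\begin{aligned}
\partial_t^2y-\Delta y+y^5&=u&&\text{in }(0,\sT)\times\Omega,\\
y&=0&&\text{on }(0,\sT)\times\partial\Omega,\\
(y(0),\partial_ty(0))&=\xi_0&&\text{in }\Omega.
\end{aligned}\qquad\right\}
\end{equation}
Here $\xi_0\in\cE:=H^1_0(\Omega)\times L^2(\Omega)$ and $u\in L^1(0,\sT;L^2)$. Given $y_d\in L^2(\Omega)$ and $\gamma,\beta_1,\beta_2\ge0$, the objective is
\[
\ell(y,u):=\tfrac12\|y(\sT)-y_d\|_{L^2}^2+\tfrac\gamma4\|y\|_{L^4(0,\sT;L^{12})}^4
+\beta_1\|u\|_{L^1(0,\sT;L^2)}+\tfrac{\beta_2}2\|u\|_{L^2(0,\sT;L^2)}^2 .
\]
The set $\uad$ consists of the controls with $\|u(t)\|_{L^2}\le\omega(t)$ almost everywhere, where $\omega\ge0$ is measurable.

This problem is due to Kunisch and Meinlschmidt \cite{KM}. Their main theorem on the state equation, \cite[Thm.~3.7]{KM}, provides a unique global solution $y\in L^4(0,\sT;L^{12})$ for each control. It does not say how large this norm can be. For this reason their existence theorem for \eqref{OCP} requires $\gamma>0$. Our main result, Theorem~\ref{thm:main}, is the estimate
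\begin{equation}\label{eq:intro}
\|y\|_{L^4(0,\sT;L^{12})}^4\le C_\Omega(1+\sT)\bigl(1+\|\xi_0\|_\cE+\|u\|_{L^1(0,\sT;L^2)}\bigr)^K,
\end{equation}
in which $K$ is an absolute constant.

\subsection*{Context}
For $u=0$ and $\Omega=\R^3$, global existence goes back to Struwe \cite{Str}, Grillakis \cite{Gri}, and Shatah and Struwe \cite{SS}. Burq, Lebeau and Planchon \cite{BLP} proved it on bounded domains. These proofs rule out concentration of a single solution at a single point. They give no estimate that is uniform on bounded sets of data.

On $\R^3$, a uniform estimate was obtained by Bahouri and G\'erard \cite{BG} and by Nakanishi \cite{Nak}. Tao \cite{Tao} made it explicit: a solution of energy $E$ has $L^4_tL^{12}_x$ norm at most $C(1+E)^{CE^{105/2}}$. In the introduction of that paper he tentatively conjectured a polynomial bound, which was known for radial solutions. The later quantitative estimates of Dodson \cite{Dod} and of Dodson and Looi \cite{DL} involve further norms of the solution besides the energy.

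Savostianov and Zelik \cite{SZ} transferred the uniform estimate to the forced equation on the torus. They point out that it is not known on bounded domains, and that it is what the attractor theory of the nonautonomous damped equation requires; see also \cite{KSZ}. For the damped equation on a bounded domain, Yan, Tang and Zhong \cite{YTZ} have a uniform bound for data that are bounded in a more regular space. Profile decompositions are available outside a convex obstacle \cite{GG} and on compact manifolds without boundary \cite{Lau}. Recently Lafontaine and Laurent \cite{LL} used such decompositions to prove a nonquantitative bound, global in time, outside certain pairs of convex obstacles. Their general framework assumes that rays do not refocus, which is false inside a ball, for example.

Our contributions are the following.
\begin{itemize}[leftmargin=1.2em]
\item We prove \eqref{eq:intro} on every smooth bounded domain, with no assumption on its geometry. To our knowledge, even the existence of some bound in terms of the data is new, also for $u=0$.
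\item We deduce the polynomial bound on $\R^3$ conjectured in \cite{Tao} (Corollary~\ref{cor:R3}).
\item We show that the control-to-state map is Lipschitz on bounded sets and weakly sequentially continuous, and that \eqref{OCP} is solvable for all $\gamma\ge0$ (Theorem~\ref{thm:ocp}).
\end{itemize}
The exponent $K$ that our proof gives is very large, and we do not try to optimize it.

Several ingredients are borrowed. Induction on the energy is Bourgain's method \cite{Bou}. Reducing the estimate to a count of concentration regions, and examining the smallest scale of concentration, follows \cite{Tao}. The dilation multiplier is that of \cite{Str,Gri,SS,BS}, and estimates that express the outgoing character of the solution appear in \cite{Nak}. The control of the boundary term by the normal derivative comes from \cite{BLP}. Lorentz transformations were used to remove momentum from a solution by Kenig and Merle \cite{KeMe}. The new point is to apply them locally, so that every step of the induction lowers the energy by a fixed \emph{factor}.

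\subsection*{Overview}
Section~\ref{sec:local} recalls the solution theory and records two multiplier identities in arbitrary Lorentz frames. Section~\ref{sec:global} proves \eqref{eq:intro}. Section~\ref{sec:control} treats the control problem. Two elementary lemmas are deferred to the appendix.

\subsection*{Notation and conventions}
We write $\xi_y:=(y,\partial_ty)$ and
\[
\sE_y(t):=\tfrac12\|\nabla y(t)\|_{L^2}^2+\tfrac12\|\partial_ty(t)\|_{L^2}^2+\tfrac16\|y(t)\|_{L^6}^6 .
\]
Points of space-time are $z=(t,x)$. The outer unit normal of $\Omega$ is $\nu$, and $\Sigma:=\R\times\partial\Omega$. Functions on $\R\times\Omega$ are extended by zero. The symbol $|\cdot|$ denotes Euclidean norms and the associated operator norm. Constants $C$ are absolute, while $C_\Omega$ may depend on $\Omega$. Both may change from line to line.

\section{Solutions and local identities}\label{sec:local}

\begin{definition}[Solution]
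Let $I$ be a compact interval and $u\in L^1(I;L^2)$. A \emph{solution} on $I$ with source $u$ is a function $y\in L^4(I;L^{12})$ with $\xi_y\in C(I;\cE)$ that satisfies Duhamel's formula for the linear Dirichlet wave equation with right-hand side $u-y^5$.
\end{definition}

These are the mild, or Shatah--Struwe, solutions of \cite{KM}. The definition makes sense because of H\"older's inequality
\begin{equation}\label{eq:interp}
\|f^5\|_{L^1(I;L^2)}=\|f\|_{L^5(I;L^{10})}^5\le\|f\|_{L^4(I;L^{12})}^4\|f\|_{L^\infty(I;L^6)}.
\end{equation}
We use two known results.

\begin{proposition}[Strichartz estimate, \cite{BSS}]
Let $|I|\le3$ and $t_0\in I$. If $v$ solves $\partial_t^2v-\Delta v=f$ on $I\times\Omega$ with Dirichlet conditions, then
\begin{equation}\label{eq:strich}
\|\xi_v\|_{C(I;\cE)}+\|v\|_{L^4(I;L^{12})}+\|v\|_{L^5(I;L^{10})}
\le C_\Omega\bigl(\|\xi_v(t_0)\|_\cE+\|f\|_{L^1(I;L^2)}\bigr).
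\end{equation}
\end{proposition}

\begin{proposition}[Global existence, {\cite{BLP}, \cite[Sect.~2 and Thm.~3.7]{KM}}]\label{prop:exist}
For each compact interval $I$, each $u\in L^1(I;L^2)$ and each datum in $\cE$ at a time $t_0\in I$, there is a unique solution on $I$. It satisfies $\sE_y(t)-\sE_y(t_0)=\int_{t_0}^t(u,\partial_ty)_{L^2}\dd s$.
\end{proposition}

In particular,
\begin{equation}\label{eq:energy}
\sE_y(t)^{1/2}\le\sE_y(t_0)^{1/2}+\|u\|_{L^1(I;L^2)}.
\end{equation}
Since the source is arbitrary, approximation by smooth solutions is easy.

\begin{lemma}\label{lem:smooth}
Let $y$ be a solution on $I=[-1,2]$ with source $u$. There are solutions $y_n\in C^\infty(I\times\overline\Omega)$ with sources $u_n$ such that $\xi_{y_n}\to\xi_y$ in $C(I;\cE)$, $y_n\to y$ in $L^5(I;L^{10})$ and $u_n\to u$ in $L^1(I;L^2)$.
\end{lemma}

\begin{proof}
Approximate $\xi_y(0)$ in $\cE$ by finite sums of Dirichlet eigenfunctions. Approximate $u-y^5$ in $L^1(I;L^2)$ by such sums $f_n$, with coefficients smooth in time. Let $y_n$ solve the linear equation with these data, and put $u_n:=f_n+y_n^5$. The claims follow from \eqref{eq:strich}.
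\end{proof}

Let $g=\operatorname{diag}(-1,1,1,1)$ be the Minkowski metric. A \emph{frame} is a system of coordinates
\[
\zeta=(\tau,w)=\Lambda(z-z_0),
\]
where $\Lambda$ is a proper orthochronous Lorentz matrix. We have $|\Lambda^{-1}|=|\Lambda|$. Lebesgue measure and the wave operator are the same in all frames. We put
\[
B_\Lambda(z_0,\rho):=\{z:|\Lambda(z-z_0)|<\rho\}.
\]
Once a frame is fixed, we identify points with their coordinates, write $\nabla=\nabla_w$, and set
\[
e:=\tfrac12(\partial_\tau y)^2+\tfrac12|\nabla y|^2+\tfrac16y^6,\qquad p:=\partial_\tau y\,\nabla y .
\]
We will constantly use that
\begin{equation}\label{eq:dec}
e-|p|\ge\tfrac16y^6 .
\end{equation}
The quantities $e$ and $p_i$ are the components $\Pi_{00}$ and $\Pi_{0i}$ of the stress-energy tensor
\[
\Pi_{\alpha\beta}:=\partial_\alpha y\,\partial_\beta y-g_{\alpha\beta}\bigl(\tfrac12\partial^\sigma y\,\partial_\sigma y+\tfrac16y^6\bigr).
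\]
All components of $\Pi$ are bounded by $Ce$. Let $\mathsf n$ be the vector field on $\Sigma$ whose components in the original coordinates are $(0,\nu)$.

\begin{lemma}[Multiplier identities]\label{lem:identities}
Let $y$ be a smooth solution on $[-1,2]$ with source $u$. Fix a frame and $\tau_1<\tau_2$. Double integrals extend over the part of $\R\times\Omega$, or of $\Sigma$, in the slab $\tau_1\le\tau\le\tau_2$.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item Let $X=(X^0,X')$ be a Lipschitz vector field on the slab, with compact support in the set $\{-1\le t\le2\}$. Then
\begin{equation}\label{eq:idX}
\Bigl[\int X^0e+X'\cdot p\dd w\Bigr]_{\tau_1}^{\tau_2}=-\iint\Pi_{\alpha\beta}\,\partial^\alpha X^\beta+\mathcal R(X),
\end{equation}
where
\[
\mathcal R(X):=\iint u\,Xy+\frac12\iint_\Sigma(\partial_\nu y)^2g(X,\mathsf n).
\]
\item Let $\chi=\chi(w)$ be smooth and compactly supported, with $[\tau_1,\tau_2]\times\operatorname{supp}\chi$ contained in $\{-1\le t\le 2\}$. Let $a\in\R$. Suppose that this set lies in $\R\times\Omega$, or that $a=0$. Then the function
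\[
M(\tau):=\int\chi\,\bigl(\tau e+w\cdot p+(y-a)\partial_\tau y\bigr)\dd w
\]
satisfies
\begin{multline}\label{eq:idM}
[M]_{\tau_1}^{\tau_2}=\iint\chi\bigl(ay^5-\tfrac13y^6\bigr)
-\iint\sum_{i=1}^3\partial_i\chi\,\bigl(\Pi_{i\beta}\zeta^\beta+(y-a)\partial_iy\bigr)\\
+\mathcal R(\chi\zeta)+\iint u\chi(y-a).
\end{multline}
\end{enumerate}
\end{lemma}

\begin{proof}
The equation gives $\partial^\alpha\Pi_{\alpha\beta}=-u\,\partial_\beta y$. On $\Sigma$ the gradient of $y$ is $\mathsf n\,\partial_\nu y$, so $\Pi(\mathsf n,X)=\frac12(\partial_\nu y)^2g(X,\mathsf n)$ there. The divergence theorem for $\Pi_{\alpha\beta}X^\beta$ yields (i).

For (ii), take $X=\chi\zeta$ in (i) and note that $\Pi^\alpha_{\ \alpha}=-\partial^\sigma y\,\partial_\sigma y-\frac23y^6$. Then add the identity obtained by testing the equation with $\chi(y-a)$, namely
\begin{multline*}
\Bigl[\int\chi(y-a)\partial_\tau y\dd w\Bigr]_{\tau_1}^{\tau_2}
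=\iint\chi\bigl(-\partial^\sigma y\,\partial_\sigma y+(u-y^5)(y-a)\bigr)\\-\iint(y-a)\nabla\chi\cdot\nabla y .
\end{multline*}
This has no term on $\Sigma$, by the assumption on $a$.
\end{proof}

\section{Global bounds}\label{sec:global}

We first describe the argument. A large Strichartz norm produces many space-time cylinders, at disjoint times, on which the potential energy concentrates. We call them bubbles. The task is to show that their number is polynomial in the energy.

Let $N(m)$ be the largest number of bubbles in a region whose energy, measured in a suitable frame, is about $m$. In such a region, take the smallest ball that carries at some time all but a fraction $c$ of this energy. Its neighborhood is covered by a bounded number of regions with energy $(1-c)m$. Farther away, the dilation identity shows that the solution is nearly an outgoing wave. A Lorentz boost in the direction of propagation then makes the local energy a small fraction of $m$. The resulting inequality is essentially $N(m)\le CN((1-c)m)$, and its solutions grow polynomially.

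Near $\Sigma$ we only use dilations centered on $\Sigma$ and boosts that are almost tangent to it. The Strichartz estimate is only used in the original coordinates.

Until the end of Subsection~\ref{sec:count}, we fix a number $E\ge E_\Omega$. The threshold $E_\Omega$ depends only on $\Omega$ and will be increased finitely many times. We put
\begin{equation}\label{eq:param}
\Theta:=E^{33},\qquad m_*:=E/\Theta,\qquad\kappa:=\Theta^{-16}m_*,\qquad\eps:=\Theta^{-26}.
\end{equation}
We also fix a smooth solution $y$ on $[-1,2]$ with source $u$ such that
\begin{equation}\label{eq:standing}
\sup_{[-1,2]}\sE_y\le E,\qquad\|u\|_{L^1(-1,2;L^2)}\le\eps .
\end{equation}
Applying \eqref{eq:idX} in the original coordinates to a smooth extension of $(0,\nu)$ gives, as in \cite{BLP},
\begin{equation}\label{eq:hidden}
\int_{-1}^2\int_{\partial\Omega}(\partial_\nu y)^2\le C_\Omega E .
\end{equation}

\subsection{Concentration}

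\begin{lemma}[Bubbles]\label{lem:bubble}
Let $I\subset[0,1]$ be a compact interval with $\|y\|_{L^5(I;L^{10})}^5=E^{1/2}$. Then there are $(t_0,x_0)\in I\times\Omega$ and $r>0$ such that $[t_0-2r,t_0+2r]\subset I$ and
\[
\int_{t_0-r}^{t_0+r}\int_{B(x_0,r)}y^6\ge E^{-31}r=Em_*r .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:strich}, $\|y\|_{L^4(I;L^{12})}\le C_\Omega E^{1/2}$. Let $h:=(100|I|)^{-1/2}$ and $f:=(|y|-h)_+$. We have
\[
\|\min(|y|,h)\|_{L^5(I;L^{10})}^5\le|I|h^2(6E)^{1/2}\le2^{-5}E^{1/2},
\]
and hence $\|f\|_{L^5(I;L^{10})}^5\ge2^{-5}E^{1/2}$. By \eqref{eq:interp}, there is $t'\in I$ with $\|f(t')\|_{L^6}\ge C_\Omega^{-1}E^{-3/2}$. Since $\|\nabla f(t')\|_{L^2}^2\le2E$, Lemma~\ref{lem:sobolev} gives a ball $B$, of radius $\rho$, with
\[
\int_Bf(t')\ge C_\Omega^{-1}E^{-5/2}\rho^{5/2}\ge E^{-3}\rho^{5/2}.
\]
On the other hand $\int f(t')\le6Eh^{-5}$. This forces $\rho\le CE^{8/5}|I|\le E^2|I|$.

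Put $r:=E^{-4}\rho\le|I|/4$, and choose $t_0$ such that $t'\in[t_0-2r,t_0+2r]\subset I$. For $|t-t_0|<r$, the bound on $\partial_ty$ gives
\[
\int_B|y(t)|\ge E^{-3}\rho^{5/2}-C\rho^{3/2}E^{1/2}r\ge\tfrac12E^{-3}\rho^{5/2}.
\]
By H\"older's inequality, $\int_By(t)^6\ge C^{-1}E^{-18}$. Integrate in $t$, and cover $B\cap\Omega$ by $CE^{12}$ balls of radius $r$ centered in $\Omega$. One of these balls has the required property.
\end{proof}

Let $J$ be the integer part of $E^{-1/2}\|y\|_{L^5(0,1;L^{10})}^5$. Then $[0,1]$ contains $J$ nonoverlapping intervals as in the lemma. We obtain \emph{bubbles}
\[
P_j:=(t_j-r_j,t_j+r_j)\times B(x_j,r_j),\qquad j=1,\dots,J,
\]
with \emph{centers} $z_j=(t_j,x_j)\in[0,1]\times\Omega$, such that
\begin{equation}\label{eq:bubbles}
\iint_{P_j}y^6\ge Em_*r_j,\qquad\text{the intervals }(t_j-2r_j,t_j+2r_j)\text{ are disjoint.}
\end{equation}
It remains to bound $J$.

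\subsection{Local energy estimates}

\begin{definition}[Cells]\label{def:cell}
Let $Q=B_\Lambda(z_0,\rho)\subset(-1,2)\times\R^3$ with $|\Lambda|\le\Theta^4$. The data $z_0$, $\Lambda$ and $\rho$ are regarded as part of $Q$.
\begin{itemize}[leftmargin=1.2em]
\item $Q$ is an \emph{interior cell} if $Q\subset\R\times\Omega$. All its points are called \emph{base points}.
\item $Q$ is a \emph{boundary cell} if $z_0\in\Sigma$ and there is $\bar z=(\bar t,\bar x)\in\Sigma$ such that $Q\subset B_\Id(\bar z,\eps)$ and $\Lambda$ fixes $(0,\bar\nu)$, where $\bar\nu:=\nu(\bar x)$. Its \emph{base points} are the points of $Q\cap\Sigma$.
\end{itemize}
We write $\sigma Q:=B_\Lambda(z_0,\sigma\rho)$ and call $\frac1{100}Q$ the \emph{core} of $Q$. In the frame $\zeta=\Lambda(z-z_0)$, the \emph{energy} of $Q$ is
\[
\sE(Q):=\int_{|w|<\rho}e(0,w)\dd w .
\]
For $m_*/\Theta\le m\le E$, let $\fC(m)$ be the class of cells with
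\[
|\Lambda|\le(E/m)^2,\qquad\sE(Q)\le\bar m:=\begin{cases}m&\text{for a boundary cell,}\\4m&\text{for an interior cell.}\end{cases}
\]
\end{definition}

Let $Q$ be a boundary cell and $\hat z=(\hat t,\hat x)$ a base point. In $B(\bar x,\eps)$, the domain $\Omega$ lies below a graph over $\bar\nu^\perp$ with slope at most $C_\Omega\eps$. Thus
\begin{equation}\label{eq:flat1}
|\nu(x)-\bar\nu|\le C_\Omega\eps,\qquad|(x-\hat x)\cdot\nu(x)|\le C_\Omega\eps|x-\hat x|\qquad\text{on }Q\cap\Sigma .
\end{equation}
Since $\Lambda$ fixes $(0,\bar\nu)$, we have $(w-\hat w)\cdot\bar\nu=(x-\hat x)\cdot\bar\nu$. Also $|x-\hat x|\le\Theta^4|\zeta-\hat\zeta|$. Therefore
\begin{equation}\label{eq:flat2}
\begin{aligned}
(w-\hat w)\cdot\bar\nu&\le\Theta^{-8}|\zeta-\hat\zeta|&&\text{on }Q\cap(\R\times\Omega),\\
|(w-\hat w)\cdot\bar\nu|&\le\Theta^{-8}|\zeta-\hat\zeta|&&\text{on }Q\cap\Sigma .
\end{aligned}
\end{equation}

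\begin{lemma}[Energy flux]\label{lem:flux}
In the frame of a cell $Q$, let $\psi$ be a Lipschitz function on the slab $\tau_1\le\tau\le\tau_2$, with $0\le\psi\le1$ and compact support in $Q$. Then
\begin{equation}\label{eq:flux}
\Bigl|\Bigl[\int\psi e\dd w\Bigr]_{\tau_1}^{\tau_2}-\iint(e\,\partial_\tau\psi-p\cdot\nabla\psi)\Bigr|\le\kappa .
\end{equation}
If $Q$ contains the closed truncated cone $|w|\le\rho+|\tau-\tau'|$, with $\tau$ between $\tau'$ and $\tau''$, then
\begin{equation}\label{eq:cone}
\int_{|w|<\rho}e(\tau',w)\dd w\le\int_{|w|<\rho+|\tau''-\tau'|}e(\tau'',w)\dd w+\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{eq:idX} with $X=\psi\partial_\tau$. In the original coordinates $|X|\le\Theta^4$. In a boundary cell $X$ is $g$-orthogonal to $(0,\bar\nu)$, so $|g(X,\mathsf n)|\le C_\Omega\eps\Theta^4$ by \eqref{eq:flat1}. In an interior cell there is no boundary term. By \eqref{eq:standing} and \eqref{eq:hidden},
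\[
|\mathcal R(X)|\le C_\Omega\eps\Theta^4E\le\Theta^{-17}E=\kappa .
\]
For \eqref{eq:cone}, take $\psi=\min\{1,\delta^{-1}(\rho+|\tau-\tau'|-|w|)_+\}$, use $|p|\le e$, and let $\delta\to0$.
\end{proof}

In the next three lemmas, $Q\in\fC(m)$ has radius $100R$, and we work in its frame. Thus the core is $\{|\zeta|<R\}$. Note that $\kappa\le\Theta^{-15}m$. By \eqref{eq:cone},
\begin{equation}\label{eq:local}
\int_{|w|<60R}e(\tau,w)\dd w\le\bar m+\kappa\le5m\qquad\text{for }|\tau|\le20R .
\end{equation}

The first lemma will start the induction.

\begin{lemma}[Small energy]\label{lem:base}
At most $C\Theta^8$ bubbles have their center in the core of $Q$ without being contained in $\{|\zeta|<2R\}$. If $m\le m_*$, no bubble is contained in $\{|\zeta|<2R\}$.
\end{lemma}

\begin{proof}
A bubble of the first kind has $r_j\ge R/(2\Theta^4)$, and its time $t_j$ lies in a fixed interval of length $2\Theta^4R$. The disjointness in \eqref{eq:bubbles} gives the first claim.

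Now let $P_j\subset\{|\zeta|<2R\}$. Let $\varphi$ equal $1$ to the left of $t_j-r_j$ and $0$ to the right of $t_j+r_j$, and let it be affine in between. On the slab $|\tau|\le2R$, put
\[
\psi:=\varphi(t)\min\{1,R^{-1}(5R-\tau-|w|)_+\}.
\]
As a function of $\zeta$, the original time $t$ satisfies $\partial_\tau t\ge1$ and $|\nabla t|\le\partial_\tau t$. By \eqref{eq:dec}, the function $p\cdot\nabla\psi-e\,\partial_\tau\psi$ is nonnegative, and on $P_j$ it is at least $y^6/(12r_j)$. From \eqref{eq:bubbles}, \eqref{eq:flux} and \eqref{eq:local} we get $Em_*/12\le5m+\kappa$. This is impossible for $m\le m_*$ and large $E$.
\end{proof}

Let $\hat\zeta=(\hat\tau,\hat w)$ be a base point of $Q$ with $|\hat\zeta|\le2R$. For $0<b\le8R$ we define
\[
\mu(b):=\frac1b\int_{|w-\hat w|<7b}|w-\hat w|\,e(\hat\tau,w)\dd w,\qquad
A_b:=\{b/2\le|\zeta-\hat\zeta|<b\}.
\]
By \eqref{eq:local} and a geometric series,
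\begin{equation}\label{eq:summable}
\mu(b)\le Cm,\qquad\sum_{b\in2^{\mathbb Z},\ b\le8R}\mu(b)\le Cm .
\end{equation}
We also need the vector field
\[
v(\zeta):=\frac{\tau w}{\max(|\tau|,|w|)^2},\qquad\zeta\ne0 .
\]
It satisfies $|v|\le1$, is homogeneous of degree zero, and is locally Lipschitz. The next lemma says that if $\mu(b)$ is small, then the energy at scale $b$ moves with velocity close to $v$.

\begin{lemma}[Outgoing estimate]\label{lem:morawetz}
For $0<b\le8R$ and every $\tau$,
\begin{equation}\label{eq:outgoing}
\int_{\{w:\ b/4\le|\zeta-\hat\zeta|\le2b\}}\bigl(e+v(\zeta-\hat\zeta)\cdot p\bigr)\dd w\le C\sqrt{m(\mu(b)+\kappa)} .
\end{equation}
The integrand is at least $y^6/6$.
\end{lemma}

\begin{proof}
The last claim is \eqref{eq:dec}. Translate the coordinates so that $\hat\zeta=0$, and put $\tilde\mu:=\mu(b)+\kappa\le Cm$. We treat $0\le\tau\le2b$. Negative times are symmetric, since $p$ and $v$ both change sign under time reflection. The set $|\tau|\le2b$, $|w|\le7b$ lies in $Q$ and in the region covered by \eqref{eq:local}.

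Let $0\le\chi\le1$ be smooth, with $\chi=1$ for $|w|\le3b$, $\chi=0$ for $|w|\ge4b$, and $|\nabla\chi|\le C/b$. Let $S:=\{3b<|w|<4b\}$.

\textbf{Step 1}: \emph{Energy outside the light cone.} The function
\[
\psi:=b^{-1}\min\{(|w|-\tau)_+,\ b,\ (7b-\tau-|w|)_+\}
\]
satisfies $\partial_\tau\psi+|\nabla\psi|\le0$. So \eqref{eq:flux} gives $\int\psi e\dd w\le\tilde\mu$ at each time $\tau\in[0,2b]$. Hence
\begin{equation}\label{eq:ext}
\int_Se\dd w\le\tilde\mu,\qquad\int\chi\,(|w|-\tau)_+\,e\dd w\le4b\tilde\mu .
\end{equation}

\textbf{Step 2}: \emph{Lower order terms.} In an interior cell, let $a$ be the mean of $y(0,\cdot)$ over $S$. In a boundary cell, let $a:=0$; in this case $y(0,\cdot)$ vanishes on $S\cap\{w\cdot\bar\nu>|w|/2\}$ by \eqref{eq:flat2}. In both cases, the inequalities of H\"older and Poincar\'e and \eqref{eq:ext} give
\begin{equation}\label{eq:poincare}
b^3a^6\le C\tilde\mu,\qquad\int_S(y-a)^2\dd w\le Cb^2\tilde\mu
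\end{equation}
at $\tau=0$. The second bound persists for $0\le\tau\le2b$, because \eqref{eq:ext} controls $\partial_\tau y$ in $L^2(S)$.

Integration by parts against $\operatorname{div}(w/|w|)=2/|w|$ gives Hardy's inequality $\int f^2/|w|\le\int|w||\nabla f|^2$ for compactly supported Lipschitz $f$. For $f=\chi(y(0,\cdot)-a)$ it yields
\[
\int\chi^2\,\frac{(y(0,w)-a)^2}{|w|}\dd w\le Cb\tilde\mu .
\]
Now define
\[
H(\tau):=\int\chi(y-a)^2\dd w,\qquad G(\tau):=\int\chi\,(\tau e+w\cdot p)\dd w .
\]
Then $M=G+\frac12H'$ is the function from Lemma~\ref{lem:identities}(ii). The last estimate, \eqref{eq:poincare}, the definition of $\mu(b)$ and the Cauchy--Schwarz inequality show that
\begin{equation}\label{eq:initial}
H(0)\le Cb^2\tilde\mu,\qquad|M(0)|\le Cb\tilde\mu .
\end{equation}

\textbf{Step 3}: \emph{The dilation identity.} We estimate the right-hand side of \eqref{eq:idM} on $[0,\tau]$. Since $ay^5-\frac13y^6\le Ca^6$, the first two integrals contribute at most $Cb\tilde\mu$, by \eqref{eq:ext} and \eqref{eq:poincare}.

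In the original coordinates, the field $\chi\zeta$ equals $\chi\,(z-\hat z)$ and is supported in $|z-\hat z|\le5\Theta^4b$. By \eqref{eq:standing}, \eqref{eq:hidden} and \eqref{eq:flat1}, we have $|\mathcal R(\chi\zeta)|\le C_\Omega\eps\Theta^4bE$. Moreover,
\begin{align*}
\Bigl|\iint u\chi(y-a)\Bigr|&\le\eps\sup_t\|y(t)-a\|_{L^2(B(\hat x,5\Theta^4b))}\\
&\le C\eps\bigl(\Theta^4bE^{1/6}+\Theta^6b^{3/2}|a|\bigr)\le C\eps\Theta^6bE^{1/6}.
\end{align*}
Both errors are at most $b\kappa$. With \eqref{eq:initial} we conclude that $M(\tau)\le Cb\tilde\mu$.

\textbf{Step 4}: \emph{Conclusion.} By \eqref{eq:ext} and $|p|\le e$, we have $G\ge-4b\tilde\mu$. Hence $H'=2(M-G)\le Cb\tilde\mu$, and \eqref{eq:initial} gives $H\le Cb^2\tilde\mu$ on $[0,2b]$. By \eqref{eq:local}, $|H'|\le C\sqrt{mH}\le Cb\sqrt{m\tilde\mu}$. Thus $G=M-\frac12H'\le Cb\sqrt{m\tilde\mu}$.

Finally, checking the cases $|w|\le\tau$ and $|w|>\tau$ separately gives
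\[
0\le\max(\tau,|w|)\,(e+v\cdot p)\le\tau e+w\cdot p+2(|w|-\tau)_+\,e .
\]
Multiply by $\chi$, integrate, and use \eqref{eq:ext}. On the domain of integration in \eqref{eq:outgoing} we have $\chi=1$ and $\max(\tau,|w|)\ge b/6$. This proves \eqref{eq:outgoing}.
\end{proof}

We now turn the outgoing property into a gain of energy.

\begin{lemma}[Energy reduction by boosts]\label{lem:boost}
There is an absolute constant $s_0\in(0,\frac14]$ with the following property. Suppose that $m>m_*$, $0<b\le8R$, $\Theta^{-8}\le s\le s_0$ and $\mu(b)\le s^2m$. Then the set
\[
A_b\cap\tfrac1{100}Q\cap(\R\times\Omega)
\]
is covered by the cores of at most $Cs^{-8}$ cells from $\fC(s^{1/8}m)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cover} to this set, with $\lambda:=s^{-1/4}$, $h:=sb$ and $d:=2b$. It gives at most $Cs^{-8}$ triples $(z,z',\rho)$. We fix one of them and choose a matrix $\Lambda'$ for it.

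The ball $U:=B_\Lambda(z,h)$ lies in $\{b/4\le|\zeta-\hat\zeta|\le2b\}$ and in $\{|\zeta|<3R\}$. Let $\zeta'$ be the coordinates of $z'$. If $z'\notin\Sigma$, put $v_0:=v(\zeta'-\hat\zeta)$. If $z'\in\Sigma$, then $Q$ is a boundary cell, and we let $v_0$ be the orthogonal projection of $v(\zeta'-\hat\zeta)$ onto $\bar\nu^\perp$. By \eqref{eq:flat2}, this projection changes the vector by at most $2\Theta^{-8}\le2s$. In both cases
\[
|v(\zeta-\hat\zeta)-v_0|\le Cs\quad\text{on }U .
\]
Write $v_0=|v_0|\theta$ with a unit vector $\theta$, chosen orthogonal to $\bar\nu$ if $z'\in\Sigma$. Since $|v_0|\le1$ and $|p|\le e$, we have $e+\theta\cdot p\le2(e+v_0\cdot p)$. Also $\kappa\le s^2m$. So \eqref{eq:outgoing} and \eqref{eq:local} give, for every $\tau$,
\begin{equation}\label{eq:null}
\int_{\{w:\ \zeta\in U\}}(e+\theta\cdot p)\dd w\le Csm .
\end{equation}

Let $\Lambda'$ be the boost that multiplies $\tau-\theta\cdot w$ by $\lambda$, multiplies $\tau+\theta\cdot w$ by $\lambda^{-1}$, and fixes the components of $w$ orthogonal to $\theta$. Then $|\Lambda'|=\lambda$, and
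\[
|\Lambda'\Lambda|\le s^{-1/4}(E/m)^2=\bigl(E/(s^{1/8}m)\bigr)^2\le\Theta^4 .
\]
If $z'\in\Sigma$, then $\Lambda'\Lambda$ fixes $(0,\bar\nu)$. Put $Q':=B_{\Lambda'\Lambda}(z',\rho)$. By Lemma~\ref{lem:cover}, $3Q'\subset U\subset Q$, and both $Q'$ and $3Q'$ are cells.

Write $\partial_\pm:=\partial_\tau\pm\theta\cdot\nabla$, and let $\nabla_\perp$ be the gradient orthogonal to $\theta$. Then
\[
e+\theta\cdot p=\tfrac12(\partial_+y)^2+\tfrac12|\nabla_\perp y|^2+\tfrac16y^6 .
\]
The energy density in the frame of $Q'$ is therefore
\begin{align*}
e'&=\tfrac14\lambda^2(\partial_+y)^2+\tfrac14\lambda^{-2}(\partial_-y)^2+\tfrac12|\nabla_\perp y|^2+\tfrac16y^6\\
&\le\lambda^2(e+\theta\cdot p)+\lambda^{-2}e .
\end{align*}
Apply \eqref{eq:cone} in the cell $3Q'$, with $\tau'=0$, and average over $|\tau''|\le\rho$. On $3Q'$, the time $\tau$ of the frame of $Q$ ranges over an interval of length at most $6\lambda\rho$. Using \eqref{eq:null} and \eqref{eq:local}, we obtain
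\[
\sE(Q')\le\kappa+\frac1{2\rho}\iint_{3Q'}e'\le\kappa+3\lambda\bigl(C\lambda^2sm+5\lambda^{-2}m\bigr)\le Cs^{1/4}m .
\]
This is at most $s^{1/8}m$ if $s_0$ is small enough. Hence $Q'\in\fC(s^{1/8}m)$.
\end{proof}

\subsection{Counting the bubbles}\label{sec:count}

For $m_*/\Theta\le m\le E$, let $N(m)$ be the largest number of centers $z_j$ in the core of a cell from $\fC(m)$. Lemma~\ref{lem:base} shows that
\begin{equation}\label{eq:Nbase}
N(m)\le C\Theta^8\qquad\text{for }m\le m_* .
\end{equation}

\begin{proposition}\label{prop:count}
There are absolute constants $C_0$ and $k$ such that
\begin{equation}\label{eq:count}
N(m)\le C_0\Theta^{81}\,(\Theta m/m_*)^k\qquad\text{for }m_*/\Theta\le m\le E .
\end{equation}
\end{proposition}

\begin{proof}
Put $c:=s_0^2/45$. We take $E$ so large that $\Theta^{-8}\le s_0$ and $\Theta^{-16}\le c$. Let $m>m_*$, and let $Q\in\fC(m)$ have radius $100R$. Then $|\Lambda|\le\Theta^2$ and $\kappa\le\Theta^{-16}m\le cm$. We count the centers $\zeta_j$ in the core of $Q$.

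\textbf{Step 1}: \emph{The smallest scale of concentration.} Let $Z$ be the set of base points $\hat\zeta$ of $Q$ with $|\hat\zeta|\le2R$. Let $r_0$ be the supremum of those $\rho\in(0,R]$ for which
\begin{equation}\label{eq:nonconc}
\int_{|w-\hat w|<\rho}e(\hat\tau,w)\dd w\le(1-c)\bar m\qquad\text{for all }\hat\zeta\in Z .
\end{equation}
Since $e$ is bounded, $r_0>0$. By monotone convergence, \eqref{eq:nonconc} holds for $\rho=r_0$. If $r_0=R$, put $\hat\zeta:=0$. Otherwise choose $\hat\zeta\in Z$ with
\begin{equation}\label{eq:conc}
\int_{|w-\hat w|<2r_0}e(\hat\tau,w)\dd w>(1-c)\bar m .
\end{equation}
From now on, $\mu(b)$ and $A_b$ refer to this point. Its original coordinates are $\hat z=(\hat t,\hat x)$.

\textbf{Step 2}: \emph{Centers close to $\hat\zeta$.} Consider the centers in the core with $|\zeta_j-\hat\zeta|<r_0/c$. We apply Lemma~\ref{lem:cover} with $\lambda=1$, $\Lambda'=\Id$ and $h=r_0$. It covers these centers by the cores of at most $Cc^{-4}$ cells $Q'\subset\{|\zeta|<2R\}$, each of radius at most $r_0$.

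If $Q'$ is of the same type as $Q$, its center belongs to $Z$, so $\sE(Q')\le(1-c)\bar m$ by \eqref{eq:nonconc}. Otherwise $Q$ is a boundary cell and $Q'$ is an interior cell. Then $\sE(Q')\le m+\kappa\le4(1-c)m$ by \eqref{eq:local}. In both cases $Q'\in\fC((1-c)m)$. So there are at most
\[
Cc^{-4}N((1-c)m)
\]
such centers. If $r_0=R$, there are no other centers in the core. We may thus assume \eqref{eq:conc} in Steps 3 and 4.

\textbf{Step 3}: \emph{The remaining centers lie in few annuli.} Among the remaining bubbles, discard those that are not contained in $\{|\zeta|<2R\}$, and those with $|t_j-\hat t|<2r_j$. By Lemma~\ref{lem:base} and \eqref{eq:bubbles}, at most $C\Theta^8$ bubbles are discarded. Call $b\in2^{\mathbb Z}$ \emph{occupied} if $A_b$ contains the center of one of the bubbles that are left. An occupied $b$ satisfies $r_0/c<b\le8R$. We claim that at most $C\Theta^9$ values of $b$ are occupied.

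Let $b$ be occupied by $P_j$. Every point of $P_j$ is at distance at least $r_j$ from $\hat z$, and $\operatorname{diam}P_j\le3r_j$. So the distances of the points of $P_j$ from $\hat z$ agree up to a factor $4$. In the frame of $Q$ they agree up to a factor $4\Theta^4$. Thus $P_j$ is covered by the annuli $A_{b'}$ with
\begin{equation}\label{eq:window}
b'\in2^{\mathbb Z},\qquad b'\le8R,\qquad(8\Theta^4)^{-1}\le b'/b\le8\Theta^4 .
\end{equation}
There are at most $C\log\Theta\le C\Theta$ such $b'$. On $P_j$, the time $\tau$ ranges over an interval of length at most $3\Theta^2r_j$. Since $Em_*\ge m/\Theta$, Lemma~\ref{lem:morawetz} gives
\[
\frac m\Theta\,r_j\le\iint_{P_j}y^6\le C\Theta^2r_j\sum_{b'}\sqrt{m(\mu(b')+\kappa)} .
\]
Hence some $b'$ in \eqref{eq:window} has $\mu(b')+\kappa\ge m/(C\Theta^8)$. As $\kappa\le\Theta^{-16}m$, it also has $\mu(b')\ge m/(C\Theta^8)$. By \eqref{eq:summable}, at most $C\Theta^8$ dyadic numbers $b'\le 8R$ have this property. Each of them is related by \eqref{eq:window} to at most $C\Theta$ values of $b$. This proves the claim.

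\textbf{Step 4}: \emph{Centers in an occupied annulus.} Let $b$ be occupied. By \eqref{eq:local} and \eqref{eq:conc}, the energy at time $\hat\tau$ in $2r_0\le|w-\hat w|<7b$ is at most $c\bar m+\kappa$. Therefore
\[
\mu(b)\le\frac{2r_0}b\cdot5m+7(c\bar m+\kappa)\le45cm=s_0^2m .
\]
So Lemma~\ref{lem:boost} applies with
\[
s_b:=\max\{(\mu(b)/m)^{1/2},\ \Theta^{-8}\}\le s_0 .
\]
It shows that $A_b$ contains at most $Cs_b^{-8}N(s_b^{1/8}m)$ of the centers under consideration.

If $s_b=\Theta^{-8}$, then $s_b^{1/8}m=m/\Theta\le m_*$. By \eqref{eq:Nbase} and Step 3, these annuli together contain at most $C\Theta^{9+64+8}$ centers. Let $\mathcal B$ be the set of the other occupied $b$. Then $\sum_{b\in\mathcal B}s_b^2\le C$ by \eqref{eq:summable}.

\textbf{Step 5}: \emph{Induction.} We have shown that the number of centers in the core of $Q$ is at most
\begin{equation}\label{eq:recursion}
C_0\Theta^{81}+Cc^{-4}N((1-c)m)+C\sum_{b\in\mathcal B}s_b^{-8}N(s_b^{1/8}m).
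\end{equation}
Here $C_0$ is an absolute constant, which we take at least as large as the constant in \eqref{eq:Nbase}. Then \eqref{eq:count} holds for $m\le m_*$ and every $k\ge0$.

All arguments of $N$ in \eqref{eq:recursion} lie in $[m_*/\Theta,(1-c)m]$, because $s_0^{1/8}\le1-c$. If \eqref{eq:count} holds on this interval and $k\ge80$, then \eqref{eq:recursion} is at most
\[
C_0\Theta^{81}(\Theta m/m_*)^k\Bigl[2^{-k}+Cc^{-4}(1-c)^k+Cs_0^{k/8-10}\Bigr].
\]
The constants in the bracket are absolute. We fix $k$ so large that the bracket is at most $1$. Induction on $n$ now proves \eqref{eq:count} for all admissible $m\le(1-c)^{-n}m_*$.
\end{proof}

\begin{corollary}\label{cor:unit}
There is an absolute constant $K_0$ such that \eqref{eq:standing} implies $\|y\|_{L^5(0,1;L^{10})}^5\le E^{K_0}$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:cover} to $[0,1]\times\Omega$, with $\Lambda=\Lambda'=\Id$, $\lambda=1$ and $h=\eps$. It covers this set by the cores of $C_\Omega\eps^{-4}$ cells; for the boundary cells we take $\bar z=z'$. All these cells belong to $\fC(E)$. Hence
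\[
J\le C_\Omega\eps^{-4}N(E)\le C_\Omega\Theta^{185+2k}.
\]
Since $\|y\|_{L^5(0,1;L^{10})}^5\le(J+1)E^{1/2}$, $\Theta=E^{33}$ and $E\ge E_\Omega$, the claim follows.
\end{proof}

\subsection{The global estimate}

\begin{theorem}[Polynomial Strichartz bound]\label{thm:main}
There is an absolute constant $K$ with the following property. For every bounded domain $\Omega\subset\R^3$ with smooth boundary there is a constant $C_\Omega$ such that, for all $\sT>0$, $\xi_0\in\cE$ and $u\in L^1(0,\sT;L^2)$, the solution of \eqref{CWE} satisfies
\[
\|y\|_{L^4(0,\sT;L^{12})}^4+\|y\|_{L^5(0,\sT;L^{10})}^5
\le C_\Omega(1+\sT)\bigl(1+\|\xi_0\|_\cE+\|u\|_{L^1(0,\sT;L^2)}\bigr)^K .
\]
\end{theorem}

\begin{proof}
Let $D:=1+\|\xi_0\|_\cE+\|u\|_{L^1(0,\sT;L^2)}$. By \eqref{eq:energy} and the Sobolev inequality, we can choose $E=C_\Omega D^6\ge E_\Omega$ such that $\sE_y\le E/2$ on $[0,\sT]$. Define $\eps$ by \eqref{eq:param}. Divide $[0,\sT]$ into at most $2+\sT+2D/\eps$ intervals $I$ with $|I|\le1$ and $\|u\|_{L^1(I;L^2)}\le\eps/2$.

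Fix one of these intervals and translate it into $[0,1]$. By Proposition~\ref{prop:exist}, $y|_I$ extends to a solution on $[-1,2]$ whose source vanishes outside $I$. The energy of this extension is at most $E/2$. Its approximations from Lemma~\ref{lem:smooth} satisfy \eqref{eq:standing} for large $n$. Corollary~\ref{cor:unit} gives, in the limit,
\[
\|y\|_{L^5(I;L^{10})}^5\le E^{K_0}.
\]
By \eqref{eq:strich}, also $\|y\|_{L^4(I;L^{12})}\le C_\Omega(E^{1/2}+E^{K_0})$. Summing over the intervals proves the theorem, because $1/\eps$ is a fixed power of $E$.
\end{proof}

\begin{corollary}[The whole space]\label{cor:R3}
Let $y$ be the global Shatah--Struwe solution \cite{SS} of $\partial_t^2y-\Delta y+y^5=0$ on $\R\times\R^3$ with data in $\dot H^1\times L^2$ and energy $E$. Then
\[
\|y\|_{L^4(\R;L^{12}(\R^3))}^4\le C(1+E)^{K/2}.
\]
\end{corollary}

\begin{proof}
By time translation and monotone convergence, it suffices to bound the norm on $[0,L]\times B(0,L)$ uniformly in $L$. Multiply the data by a cutoff that equals $1$ on $B(0,2L)$ and is supported in $B(0,4L)$. By Hardy's inequality, the new data have norm at most $CE^{1/2}$ in $\dot H^1\times L^2$. Let $\tilde y$ be the corresponding solution.

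By finite speed of propagation, $\tilde y=y$ on $[0,L]\times B(0,L)$, and $\tilde y$ is supported in $|x|\le5L$ for $0\le t\le L$. Hence $(6L)^{1/2}\tilde y(6Lt,6Lx)$ solves \eqref{CWE} in the unit ball, with $u=0$ and $\sT=1/6$. This scaling preserves the norm of the data and the $L^4_tL^{12}_x$ norm. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}[Damping]
Let $\alpha\ge0$, and let $y$ be a Shatah--Struwe solution of $\partial_t^2y+\alpha\partial_ty-\Delta y+y^5=f$ in $\Omega$ with Dirichlet conditions. The energy inequality bounds $\alpha\partial_ty$ in $L^1(t,t+1;L^2)$. Theorem~\ref{thm:main} with $u=f-\alpha\partial_ty$ then gives
\[
\|y\|_{L^4(t,t+1;L^{12})}^4\le C_{\Omega,\alpha}\bigl(1+\|\xi_y(t)\|_\cE+\|f\|_{L^1(t,t+1;L^2)}\bigr)^{3K}.
\]
For the pure quintic nonlinearity, this is the Dirichlet analogue of the energy-to-Strichartz estimate proved in \cite{SZ} on the torus.
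\end{remark}

\section{Optimal control}\label{sec:control}

\subsection{The control-to-state map}

\begin{proposition}[Lipschitz continuity on bounded sets]
Let $y$ and $\tilde y$ solve \eqref{CWE} with data $(\xi_0,u)$ and $(\tilde\xi_0,\tilde u)$. Suppose that both pairs have norm at most $D$ in $\cE\times L^1(0,\sT;L^2)$. Then
\begin{multline*}
\|\xi_y-\xi_{\tilde y}\|_{C([0,\sT];\cE)}+\|y-\tilde y\|_{L^4(0,\sT;L^{12})}\\
\le\exp\bigl(C_\Omega(1+\sT)(1+D)^K\bigr)\bigl(\|\xi_0-\tilde\xi_0\|_\cE+\|u-\tilde u\|_{L^1(0,\sT;L^2)}\bigr).
\end{multline*}
\end{proposition}

\begin{proof}
Let $\delta>0$ be small, depending only on $\Omega$. By Theorem~\ref{thm:main}, we can divide $[0,\sT]$ into at most $C_\Omega(1+\sT)(1+D)^K$ intervals $I$ of length at most $1$, on which $y$ and $\tilde y$ have $L^5(I;L^{10})$ norm at most $\delta$. On such an interval,
\[
\|y^5-\tilde y^5\|_{L^1(I;L^2)}\le5\delta^4\|y-\tilde y\|_{L^5(I;L^{10})}.
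\]
This term can be absorbed when \eqref{eq:strich} is applied to $y-\tilde y$. Iterating over the intervals gives the claim.
\end{proof}

We now fix $\xi_0$ and write $y_u$ for the state that belongs to $u$.

\begin{proposition}[Weak continuity]\label{prop:weak}
If $u_n\rightharpoonup u$ in $L^1(0,\sT;L^2)$, then $y_{u_n}\to y_u$ in $C([0,\sT];L^2)$ and $y_{u_n}\rightharpoonup y_u$ in $L^4(0,\sT;L^{12})$.
\end{proposition}

\begin{proof}
Put $y_n:=y_{u_n}$. The sequence $(u_n)$ is bounded. So $(\xi_{y_n})$ is bounded in $C([0,\sT];\cE)$ by \eqref{eq:energy}, and $(y_n)$ is bounded in $L^4(0,\sT;L^{12})$ by Theorem~\ref{thm:main}. By the theorems of Rellich and Arzel\`a--Ascoli, every subsequence has a further subsequence that converges in $C([0,\sT];L^5)$ and weakly in $L^4(0,\sT;L^{12})$. Its limit $\bar y$ lies in $L^\infty(0,\sT;H^1_0)$, and $y_n^5\to\bar y^5$ in $C([0,\sT];L^1)$ along it.

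Dirichlet eigenfunctions are bounded. We can therefore pass to the limit in Duhamel's formula, tested with any eigenfunction. This shows that $\bar y$ solves the linear equation with data $\xi_0$ and right-hand side $u-\bar y^5$. By \eqref{eq:interp}, this right-hand side belongs to $L^1(0,\sT;L^2)$. Hence $\xi_{\bar y}\in C([0,\sT];\cE)$, and $\bar y$ is a solution of \eqref{CWE}. By uniqueness $\bar y=y_u$, so the whole sequence converges.
\end{proof}

\subsection{Existence of optimal controls}

\begin{theorem}\label{thm:ocp}
Let $\beta_2>0$ or $\omega\in L^1(0,\sT)$. Then, for every $\gamma\ge0$, problem \eqref{OCP} has a globally optimal pair $(y_{\bar u},\bar u)$, where $y_{\bar u}$ is the unique solution of \eqref{CWE} with source $\bar u$.
\end{theorem}

\begin{proof}
The control $0$ is admissible and has finite cost. Let $(u_n)$ be a minimizing sequence. If $\beta_2>0$, a subsequence converges weakly in $L^2(0,\sT;L^2)$. If $\omega\in L^1(0,\sT)$, write $u_n=\omega v_n$ with $v_n$ in the unit ball of $L^\infty(0,\sT;L^2)$, and extract a weak-$*$ convergent subsequence of $(v_n)$.

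In either case $u_n\rightharpoonup\bar u$ in $L^1(0,\sT;L^2)$ along a subsequence. Since $\uad$ is closed and convex, $\bar u\in\uad$. Proposition~\ref{prop:weak} and the weak lower semicontinuity of norms give $\ell(y_{\bar u},\bar u)\le\liminf_n\ell(y_{u_n},u_n)$.
\end{proof}

\begin{remark}
For $\gamma>0$ this is \cite[Thm.~4.1]{KM}. For $\gamma=0$, \cite[Prop.~4.2]{KM} only provides a state that is a weak solution, possibly not unique and not known to lie in $L^4(0,\sT;L^{12})$. The optimality conditions of \cite[Sect.~4.2]{KM} concern Shatah--Struwe solutions and allow $\gamma=0$. Theorem~\ref{thm:ocp} supplies a minimizer in that class.
\end{remark}

\appendix
\section{Auxiliary results}

The first lemma is a known refinement of the Sobolev inequality; see \cite{PP}. We include the short proof, which uses the method of Hedberg \cite{Hed}.

\begin{lemma}\label{lem:sobolev}
For $f\in H^1(\R^3)$ let $[f]:=\sup_{x,\rho}\rho^{-5/2}\int_{B(x,\rho)}|f|$. Then
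\[
\|f\|_{L^6}^6\le C\|\nabla f\|_{L^2}^2\,[f]^4 .
\]
\end{lemma}

\begin{proof}
Let $F$ be the Hardy--Littlewood maximal function of $|\nabla f|$, and let $x$ be a Lebesgue point of $f$. Summing the Poincar\'e inequality over the balls $B(x,2^{-n}\rho)$ gives
\[
|f(x)|\le C\rho F(x)+C\rho^{-1/2}[f]\qquad\text{for all }\rho>0 .
\]
Optimizing in $\rho$ yields $|f|^6\le CF^2[f]^4$ almost everywhere. It remains to use $\|F\|_{L^2}\le C\|\nabla f\|_{L^2}$.
\end{proof}

The second lemma covers a set by balls that either avoid $\Sigma$ or are centered on it. It leaves room to change the frame of each ball afterwards.

\begin{lemma}\label{lem:cover}
Let $\Lambda$ be a Lorentz matrix, $\lambda\ge1$ and $0<h\le d$. Let $Y\subset\R\times\Omega$ be a set with $\operatorname{diam}(\Lambda Y)\le d$. There are at most $C(\lambda^4d/h)^4$ triples $(z,z',\rho)$, with $z\in Y$ and $0<\rho<h$, that have the following property. Choose for each triple any Lorentz matrix $\Lambda'$ with $|\Lambda'|\le\lambda$, and put $Q':=B_{\Lambda'\Lambda}(z',\rho)$. Then:
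\begin{enumerate}[label=(\roman*),leftmargin=2.2em]
\item the sets $\frac1{100}Q'$ cover $Y$;
\item $3Q'\subset B_\Lambda(z,h)$;
\item either $z'\in\Sigma$ or $3Q'\subset\R\times\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h_1:=10^{-3}\lambda^{-2}h$ and $h_2:=10^{-3}\lambda^{-2}h_1$. Let $z$ run through a maximal subset of $Y$ that is $h_2$-separated for the norm $|\Lambda\,\cdot\,|$. This subset has at most $C(d/h_2)^4$ elements, and the balls $B_\Lambda(z,h_2)$ cover $Y$.

If $B_\Lambda(z,h_1)$ does not meet $\Sigma$, put $z':=z$ and $\rho:=100\lambda h_2$. Then
\[
B_\Lambda(z,h_2)\subset\tfrac1{100}Q',\qquad3Q'\subset B_\Lambda(z,300\lambda^2h_2)\subset B_\Lambda(z,h_1)\subset\R\times\Omega .
\]
Otherwise choose $z'\in\Sigma\cap B_\Lambda(z,h_1)$ and put $\rho:=200\lambda h_1$. Then
\[
B_\Lambda(z,h_2)\subset B_\Lambda(z',2h_1)\subset\tfrac1{100}Q',\qquad3Q'\subset B_\Lambda(z,601\lambda^2h_1)\subset B_\Lambda(z,h).\qedhere
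\]
\end{proof}

\end{document}
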